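# A nonamenable contracting group and coarse embeddings into $\ell_q$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We construct a contracting self-similar group that is not amenable. This answers the well-known question of whether all contracting groups are amenable. The group is generated by seven involutions, and it does not even have the Haagerup property.

The construction resembles the zig-zag recursion of Reingold, Vadhan and Wigderson with the squaring step removed. A semidirect product lets a fixed number of generators drive arbitrarily many commuting copies of the group at once. These copies supply the amplification that squaring provides in their recursion.

Finite quotients of the same groups settle a second question. For all $2\le p<q<\infty$, they give graphs of degree 7 that embed coarsely into $\ell_q$ but not into $L_p$.

**Contents**

1. Introduction
2. Preliminaries
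3. The group and the recursion
4. Analysis of one step
5. A variation: coarse embeddings

## 1. Introduction

**1.1. Contracting groups.** Let $X$ be a finite alphabet. An automorphism $g$ of the tree of words over $X$ permutes the first letter $x$ of a word. It then acts on the rest of the word by another automorphism $g|_x$, its *section* at $x$. A group of such automorphisms is *self-similar* if it contains the sections of its elements. Informally, it is *contracting* if the sections of a long element are shorter by a definite factor.

These groups include Grigorchuk's group of intermediate growth [Gri84] and the iterated monodromy groups of expanding maps [Nek05]. Several facts suggest that they are small.

- Their orbits on infinite words have polynomial growth [Nek05].
- They contain no nonabelian free subgroup [Nek10].
- Many of them are known to be amenable.

The last item is the outcome of a long line of work. Bartholdi and Virág [BV05] proved by a random walk argument that the Basilica group is amenable. Their method was developed in [Kai05], and extended to automata of bounded and of linear activity in [BKN10], [AAV13]. A different approach appears in [JNS16]. The strongest result we know is due to Matte Bon, Nekrashevych and Zheng [MNZ23]: a finitely generated contracting group is amenable if its limit space has Ahlfors-regular conformal dimension less than 2.

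Whether *every* contracting group is amenable is a basic question of the subject (see [Nek10], [MNZ23]), and to our knowledge it has remained open. We show that the answer is no. Below, $\operatorname{len}$ denotes word length.

**Theorem 1.1.** *There is a self-similar group $G$, generated by seven involutions, such that*
$$\operatorname{len}(g|_x)\le \frac{\operatorname{len}(g)+2}{3}\qquad\text{for all } g\in G,\ x\in X,$$
*and $G$ is not amenable. In fact, $G$ does not have the Haagerup property.*

The seven generators and the identity are the states of a finite automaton. By [Nek10], $G$ is therefore also a nonamenable automaton group with no nonabelian free subgroup.

**1.2. Overview of the construction.** The expanders of [RVW02] are built by alternating two operations. Squaring enlarges the spectral gap and raises the degree. The zig-zag product brings the degree back down at a bounded cost in the gap. In groups, the zig-zag product is a semidirect product [ALW01], and Rozenman, Shalev and Wigderson [RSW06] ran the whole recursion inside the automorphism group of a tree.

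For our purpose squaring is harmful, because it makes sections longer. We amplify by taking many commuting copies instead. This is the analogue of tensoring, which in [RVW02] serves only to speed up the computation. Three parameters describe the situation.

**Definition 1.2.** A group $G$, with a given list of $d$ generating involutions, is a *$(d,N,R)$-group* if there are homomorphisms $\varphi_1,\dots,\varphi_N:G\to G$ such that

1. $\varphi_i(g)$ commutes with $\varphi_k(h)$ for all $g,h\in G$ and $i\ne k$;
2. $\operatorname{len}\big(\varphi_1(s)\varphi_2(s)\cdots\varphi_N(s)\big)\le R$ for every generator $s$.

Thus one step in all $N$ copies simultaneously costs only $R$ steps in $G$. We prove that when $N>dR^2$, a vector that is almost invariant under $G$ lies close to a vector that is *more* nearly invariant under one of the copies. Iterating, we find infinitely many group elements that barely move the original vector. This cannot happen in the regular representation.

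It remains to find a contracting group with $N>dR^2$. We construct contracting $(7,N,100)$-groups for all large $N$.

**1.3. The zig-zag analogy.** Six of our generators only permute the first letter. They generate a finite group $A$, which plays the role of the small graph. The seventh generator $t$ fixes the first letter, and its sections list all seven generators, each repeated many times.

An element of $G$ is described by a tuple of sections together with a permutation $a\in A$. A step along one of the first six generators changes only $a$. A step along $t$ changes only the tuple, and $a$ decides which generator is applied in which coordinate. So $a$ is an edge label stored in the name of the vertex, and $t$ is a rotation map in the sense of [RVW02]. As in that paper, the number of generators does not depend on the number of labels. This is why $N$ can grow while $d$ and $R$ stay fixed.

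**1.4. Intuition.** Fix a generator $s$ and a unit vector $\xi$ in a Hilbert space on which $G$ acts. Each involution $\varphi_i(s)$ splits the space into a part it fixes and a perpendicular part it negates. Since these involutions commute, $\xi$ splits into components indexed by the set $J$ of involutions that negate them. Suppose we want to make $\xi$ nearly invariant under $\varphi_i(s)$. Only the components with $i\in J$ matter, and there are two kinds.

- If $J$ contains another index $k$, then averaging over the $k$th copy of $G$ almost annihilates the component. This averaging commutes with the $i$th copy.
- If $J=\{i\}$, then the product $\varphi_1(s)\cdots\varphi_N(s)$ negates the component. This product is a short word, so these $N$ components have small total energy. A typical one has only a $1/N$ share of it.

So we average over all copies but one. This moves $\xi$ by an enormous constant times its displacement. The constant is harmless, because the displacements in later rounds decrease geometrically.

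**1.5. Related ideas.** Our groups are modelled on spinal groups [BGŠ03]. The difference is that $t$ occurs many times among its own sections. Comparing a self-similar group with its sections is also the method of [BV05] and [Kai05], where the inequality runs in the opposite direction.

The analysis in Section 4 can be read as a quantitative form of Shalom's splitting of cohomology for product groups [Sha00]. Smoothing and then projecting onto Rademacher functions is the scheme used by Mendel and Naor for metric cotype [MN08]. They also brought the zig-zag recursion to Banach spaces [MN14]. The conclusion of Theorem 3.5 resembles Cornulier's relative property (T) for subsets [Cor06], except that our subset depends on the vector.

**1.6. Extensions.**

*The exponent 2.* The criterion of [MNZ23] works by showing that the lengths of sections contract in the $\ell_p$ norm for some $p<2$. For every $q>2$ we obtain nonamenable groups in which they contract in the $\ell_q$ norm (Corollary 3.6). So the threshold 2 for this kind of contraction cannot be raised.

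*Coarse embeddings.* For $2\le p<q$, the space $\ell_q$ does not embed coarsely into $L_p$ [JR06], [MN08]. Kasparov and Yu [KY06] raised the question of whether a space of bounded geometry can witness this. The standard obstructions among bounded-degree graphs are expanders and the relative expanders of [AT15], but they exclude all finite exponents at once. We know of no earlier example, even for $p=2$.

**Theorem 1.3.** *For all $2\le p<q<\infty$ there is a sequence of finite Cayley graphs of degree $7$ that embeds coarsely into $\ell_q$ but not into any $L_p$ space.*

**1.7. Organization.** Section 2 fixes notation. Section 3 defines the groups, states the estimate for one step of the recursion, and deduces Theorem 1.1. Section 4 proves that estimate, and Section 5 proves Theorem 1.3. The only outside results used in the proofs are Følner's criterion and the uniform convexity of $L_r$ for $1<r<\infty$.

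## 2. Preliminaries

**2.1. Trees and sections.** For an automorphism $g$ of the tree of words and a word $w$, the section $g|_w$ is defined by $g(ww')=g(w)\,g|_w(w')$. Then
$$(gh)|_w=g|_{h(w)}\,h|_w,\qquad g|_{ww'}=(g|_w)|_{w'}.$$
An automorphism is determined by its action on $X^k$ and its sections at the words in $X^k$. It is *rooted* if its sections at all letters are trivial. We say that it *fixes* $X^k$ if it fixes every word of length $k$. For automorphisms that fix $X$, sections multiply letter by letter.

A self-similar group $G$ is *contracting* if there is a finite set $\mathcal N\subset G$ such that, for each $g\in G$, all sections $g|_w$ with $w$ long enough lie in $\mathcal N$.

**2.2. Displacement and amenability.** Let $G$ be generated by involutions $s_0,\dots,s_{d-1}$, and let $2\le p<\infty$. An *$L_p$-representation* $\pi$ is an action of $G$ by linear isometries on a real space $L_p(\Omega,\mu)$. The *displacement* of a vector $\xi$ is
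$$D_\pi(\xi)=\Big(\sum_{j}\|\pi(s_j)\xi-\xi\|^p\Big)^{1/p}.$$
By the triangle inequality,
$$\|\pi(g)\xi-\xi\|\le \operatorname{len}(g)\,D_\pi(\xi).\tag{1}$$

A representation on a Hilbert space is *mixing* if $\langle\pi(g_k)\xi,\xi\rangle\to0$ for every $\xi$ and every sequence of distinct elements $g_k$. The group has the *Haagerup property* if some mixing representation has unit vectors of arbitrarily small displacement. Amenable groups have this property: the regular representation is mixing, and normalized indicators of Følner sets are such vectors.

**2.3. Coarse embeddings.** A sequence of finite connected graphs $\Gamma_k$ *embeds coarsely* into a Banach space if there are 1-Lipschitz maps $f_k$ from $\Gamma_k$ to that space, and a single nondecreasing unbounded function $\rho$, such that
$$\|f_k(a)-f_k(b)\|\ge\rho(\operatorname{dist}(a,b))\qquad\text{for all }k\text{ and all }a,b\in\Gamma_k.$$

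## 3. The group and the recursion

**3.1. The group.** The construction has two integer parameters, $L\ge1$ and $n\ge3$. For Theorem 1.1 the reader may take $L=1$. Put
$$V=\mathbb Z_{28L}\times\mathbb Z_n,\qquad X=V\times\{0,1\}.$$
We write letters as $(y,z,e)$ or as $(v,e)$. For $0\le j\le6$, define an interval and a *block* by
$$I_j=\{2jL,\dots,2jL+L-1\},\qquad B_j=I_j\times\mathbb Z_n\subset V.$$

**Definition 3.1.** The group $G(L,n)$ is generated by $s_0,\dots,s_6$. The generators $s_1,\dots,s_6$ are rooted, and act on a letter $(y,z,e)$ as follows.

- $s_1$ replaces $y$ by $-y$, and $s_2$ replaces $y$ by $1-y$.
- $s_3$ replaces $z$ by $-z$, and $s_4$ replaces $z$ by $1-z$.
- $s_5$ flips $e$ if $(y,z)=(0,0)$, and $s_6$ flips $e$ if $(y,z)\in B_0$.

The generator $s_0=t$ fixes $X$, and its sections are
$$t|_{x}=\begin{cases}s_j&\text{if }x\in B_j\times\{0\},\quad 0\le j\le 6,\\ 1&\text{otherwise.}\end{cases}$$

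This defines $t$ by induction on the length of a word. Clearly $s_1,\dots,s_6$ are involutions. Every section of $t^2$ at a letter is $1$ or $t^2$, so the same induction gives $t^2=1$. Sections of generators are generators or trivial, so $G=G(L,n)$ is self-similar.

The products $s_2s_1$ and $s_4s_3$ add 1 to $y$ and to $z$, respectively. Hence $G$ contains all translations of $V$, and its rooted elements act transitively on $X$.

**Proposition 3.2.** *For all $g\in G$ and $x\in X$,*
$$\operatorname{len}(g|_x)\le 1+\frac{\operatorname{len}(g)-1}{L+2}.$$
*In particular, $G$ is contracting, with $\mathcal N=\{1,s_0,\dots,s_6\}$.*

*Proof.* Let the *height* of $(y,z,e)$ be the distance from $y$ to $0$ in the cycle $\mathbb Z_{28L}$. A rooted generator changes the height by at most 1, and $t$ does not change it. Letters over $B_j$ have heights in $I_j$, and distinct intervals $I_j$ are at distance at least $L+1$.

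Write $g=a_m\cdots a_1$ as a shortest word, and put $x_0=x$ and $x_i=a_i(x_{i-1})$. Then
$$g|_x=a_m|_{x_{m-1}}\cdots a_1|_{x_0}.$$
The $i$th factor is trivial unless $a_i=t$ and $x_{i-1}\in B_j\times\{0\}$ for some $j$. In that case it equals $s_j$.

Group these factors into maximal runs with the same $j$, and suppose there are $r$ runs. Each run multiplies to $s_j$ or $1$, so $\operatorname{len}(g|_x)\le r$. Between consecutive runs the letter passes from one block to another, which takes at least $L+1$ rooted generators. Hence $m\ge r+(r-1)(L+1)$, which is the stated bound.

The bound shows that passing to a section strictly shortens every element of length at least 2. This gives the last assertion. ∎

For $v\in B_0$ and $g\in G$, let $\varphi_v(g)$ be the automorphism that fixes $X$, has section $g$ at both $(v,0)$ and $(v,1)$, and has trivial sections at all other letters. Each $\varphi_v$ is a homomorphism, and the images for different $v$ commute.

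**Proposition 3.3.** *Each $\varphi_v$ maps $G$ into $G$. With these maps, $G(L,n)$ is a $(7,\,Ln,\,100L)$-group.*

*Proof.* Let $c=s_2s_1$ and $t_j=c^{-2jL}\,t\,c^{2jL}$. Then $\operatorname{len}(t_j)\le48L+1$. The element $t_j$ fixes $X$, and its sections at letters are involutions or trivial. For $v\in B_0$,
$$t_j|_{(v,0)}=s_j,\qquad t_j|_{(v,1)}=1.\tag{2}$$

For $W\subseteq B_0$, let $\sigma_W$ be the rooted automorphism that flips $e$ exactly when $v\in W$. It is a product of conjugates of $s_5$ by translations, so it lies in $G$.

The element $t_j\sigma_Wt_j\sigma_W$ fixes $X$, and its section at $x$ is $t_j|_x\cdot t_j|_{\sigma_W(x)}$. If $x$ is not over $W$, this is $(t_j|_x)^2=1$. If $x$ is over $W$, it is $s_j$, by (2). Therefore
$$t_j\,\sigma_W\,t_j\,\sigma_W=\prod_{v\in W}\varphi_v(s_j).$$

Taking $W=\{v\}$ shows that $\varphi_v(G)\subseteq G$. For $W=B_0$ we have $\sigma_W=s_6$, so the left side has length at most $96L+4\le100L$. Finally, $|B_0|=Ln$. ∎

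If $g$ fixes $X^k$ but not $X^{k+1}$, then $\varphi_v(g)$ fixes $X^{k+1}$ but not $X^{k+2}$. So for every composition $\psi_k$ of $k$ of the maps $\varphi_v$,
$$\psi_k(s_5)\text{ fixes }X^k\text{ but not }X^{k+1}.\tag{3}$$

**3.2. The recursion.** The next theorem describes a single step. We prove it in Section 4, after drawing its consequences.

**Theorem 3.4.** *Let $2\le p<\infty$, and let $G$ be a $(d,N,R)$-group with $N>dR^p$. There are constants $\theta<1$ and $K$ with the following property. For every $L_p$-representation $\pi$ and every vector $\xi$, there are an index $i$ and a vector $\xi'$ such that*
$$\|\xi'-\xi\|\le K\,D_\pi(\xi),\qquad D_{\pi\circ\varphi_i}(\xi')\le\theta\,D_\pi(\xi).$$

Since $\pi\circ\varphi_i$ is again an $L_p$-representation of $G$, the step can be repeated.

**Theorem 3.5.** *Under the same hypotheses there is a constant $C$ with the following property. For every $L_p$-representation $\pi$ and every vector $\xi$, there are indices $i_1,i_2,\dots$ such that the maps $\psi_k=\varphi_{i_1}\circ\cdots\circ\varphi_{i_k}$ satisfy*
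$$\|\pi(\psi_k(s))\xi-\xi\|\le C\,D_\pi(\xi)$$
*for all $k\ge1$ and all generators $s$.*

*Proof.* Let $D=D_\pi(\xi)$, $\xi_0=\xi$ and $\psi_0=\mathrm{id}$. Apply Theorem 3.4 to $\pi\circ\psi_k$ and $\xi_k$ to obtain $i_{k+1}$ and $\xi_{k+1}$. By induction,
$$D_{\pi\circ\psi_k}(\xi_k)\le\theta^kD,\qquad\|\xi_{k+1}-\xi_k\|\le K\theta^kD.$$
Hence $\|\xi_k-\xi\|\le KD/(1-\theta)$ for all $k$, and
$$\|\pi(\psi_k(s))\xi-\xi\|\le\|\pi(\psi_k(s))\xi_k-\xi_k\|+2\|\xi_k-\xi\|\le\Big(1+\frac{2K}{1-\theta}\Big)D.\qquad∎$$

*Proof of Theorem 1.1.* Let $L\ge1$, $n=80000L$ and $G=G(L,n)$. Then $Ln>7(100L)^2$. By Proposition 3.3, Theorem 3.5 applies with $p=2$.

Let $\xi$ be a unit vector in a mixing representation $\pi$, and let $\psi_k$ be the maps given by Theorem 3.5. By (3), the elements $\psi_k(s_5)$ are distinct. So $\|\pi(\psi_k(s_5))\xi-\xi\|\to\sqrt2$, and therefore
$$D_\pi(\xi)\ge\sqrt2/C.$$
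Thus $G$ does not have the Haagerup property, and in particular it is not amenable. For $L=1$, Proposition 3.2 is the inequality in the theorem. ∎

For $L=1$ the alphabet has $4{,}480{,}000$ letters. We have not tried to make it smaller. Large values of $L$ give the first extension.

**Corollary 3.6.** *For every $q>2$ there is a nonamenable contracting group in which all but finitely many elements satisfy*
$$\sum_{x\in X}\operatorname{len}(g|_x)^q\le\tfrac12\operatorname{len}(g)^q.$$

*Proof.* We have just seen that $G(L,80000L)$ is not amenable. Its alphabet has $O(L^2)$ letters. If $\operatorname{len}(g)\ge L$, then Proposition 3.2 gives $\operatorname{len}(g|_x)\le2\operatorname{len}(g)/L$. It suffices to take $L$ so large that $|X|(2/L)^q\le1/2$. ∎

## 4. Analysis of one step

We now prove Theorem 3.4. The two claims below correspond to the two cases in Section 1.4.

**4.1. The two cases.** The first claim says that a long average nearly annihilates every vector that is negated by a generator. No spectral gap is needed for this.

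**Claim 4.1.** *For every $\eta>0$ there is an integer $T=T(\eta,d,p)$ with the following property. Let $b_1,\dots,b_d$ be linear isometries of an $L_p$ space onto itself, and put*
$$B=\frac{I+b_1+\dots+b_d}{d+1},\qquad M=\frac1T\sum_{k=0}^{T-1}B^k.$$
*Then $\|M(I-b_j)\|\le\eta$ for every $j$.*

*Proof of claim.* The dual of $L_p$ is uniformly convex [Cla36]. That is, there is $\delta=\delta(\eta,p)>0$ such that any two unit vectors $u,u'$ of the dual with $\|u-u'\|\ge\eta$ satisfy $\|u+u'\|\le2(1-\delta)$. Choose $T\ge2(d+1)/(\delta\eta)$.

Let $f$ be a unit vector of the dual, and put $u=M^*f$. Then $\|u\|\le1$. Since $M(I-B)=(I-B^T)/T$, where $B^T$ is the $T$th power, we have $\|u-B^*u\|\le2/T$.

Suppose that $\|u-b_j^*u\|>\eta$. Then $\|u\|>\eta/2$, and uniform convexity gives $\|u+b_j^*u\|\le2(1-\delta)\|u\|$. Hence
$$\|u-B^*u\|\ge\|u\|-\|B^*u\|\ge\frac{2\delta\|u\|}{d+1}>\frac{\delta\eta}{d+1}\ge\frac2T,$$
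a contradiction. So $\|(I-b_j^*)M^*\|\le\eta$, and the claim follows by taking adjoints. ∎

The operator $M$ is an average of products of fewer than $T$ of the $b_j$. Hence
$$\|M\|\le1,\qquad\|M\xi-\xi\|\le T\max_j\|b_j\xi-\xi\|.\tag{4}$$

The second claim says that the components negated by exactly one copy must share the available energy.

**Claim 4.2.** *Let $a_1,\dots,a_N$ be commuting linear isometries of an $L_p$ space, with $p\ge2$ and $a_i^2=I$. Put*
$$\Pi_i=\frac{I-a_i}{2}\prod_{k\ne i}\frac{I+a_k}{2}.$$
*Then $\sum_i\|\Pi_iw\|^p\le\|w\|^p$ for every vector $w$.*

*Proof of claim.* For $\epsilon\in\{0,1\}^N$, let $w_\epsilon=a_1^{\epsilon_1}\cdots a_N^{\epsilon_N}w$. With $\epsilon$ uniformly distributed, $\Pi_iw=\mathbb E_\epsilon[(-1)^{\epsilon_i}w_\epsilon]$. At almost every point $\omega$ of the measure space,
$$\Big(\sum_i|\Pi_iw(\omega)|^p\Big)^{1/p}\le\Big(\sum_i|\Pi_iw(\omega)|^2\Big)^{1/2}\le\big(\mathbb E_\epsilon|w_\epsilon(\omega)|^2\big)^{1/2}\le\big(\mathbb E_\epsilon|w_\epsilon(\omega)|^p\big)^{1/p}.$$
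The middle step is Bessel's inequality for the orthonormal functions $(-1)^{\epsilon_i}$. The outer steps use $p\ge2$. Now raise to the power $p$, integrate over $\omega$, and use $\|w_\epsilon\|=\|w\|$. ∎

**4.2. Combining the cases.** Let $\Lambda$ be the largest length of any element $\varphi_i(s_j)$. Since $N>dR^p$, we can fix $\eta>0$ so small that
$$\theta:=\Big(\frac{dR^p}{N}\Big)^{1/p}+d^{1/p}N\Lambda\eta<1.$$
Let $T$ be given by Claim 4.1, and put $K=NT\Lambda$. None of these constants depends on $\pi$ or $\xi$.

Write $D=D_\pi(\xi)$. Let $M_k$ be the operator of Claim 4.1 for the isometries $\pi(\varphi_k(s_j))$, $0\le j<d$. We average over all copies except the $i$th:
$$Q_i=\prod_{k\ne i}M_k,\qquad\xi_i=Q_i\xi.$$
By (1) and (4),
$$\|\xi_i-\xi\|\le\sum_{k\ne i}\|M_k\xi-\xi\|\le KD.\tag{5}$$

Fix a generator $s$. Put $a_k=\pi(\varphi_k(s))$ and $P_k=(I+a_k)/2$, and let $\Pi_i$ be as in Claim 4.2. By Claim 4.1,
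$$\|M_k-M_kP_k\|=\tfrac12\|M_k(I-a_k)\|\le\eta.$$
The operators $M_k$ and $P_k$ have norm at most 1, and operators with different indices commute. Replacing one factor at a time therefore gives
$$\Big\|Q_i-Q_i\prod_{k\ne i}P_k\Big\|\le N\eta.\tag{6}$$

Let $w=(I-a_1a_2\cdots a_N)\xi$. By Definition 1.2 and (1), $\|w\|\le RD$. We have $\Pi_ia_i=-\Pi_i$, and $\Pi_ia_k=\Pi_i$ for $k\ne i$. Hence
$$\Pi_iw=2\Pi_i\xi=\Big(\prod_{k\ne i}P_k\Big)(I-a_i)\xi.\tag{7}$$

Since $a_i$ commutes with $Q_i$, we have $(I-a_i)\xi_i=Q_i(I-a_i)\xi$. Also $\|(I-a_i)\xi\|\le\Lambda D$ by (1). So (6) and (7) give
$$\|(I-a_i)\xi_i\|\le\|\Pi_iw\|+N\eta\Lambda D.\tag{8}$$

By Claim 4.2, $\sum_i\|\Pi_iw\|^p\le(RD)^p$. This holds for each of the $d$ generators $s$. Taking the $\ell_p$ norm of (8) over all pairs $(i,s)$, we obtain
$$\Big(\sum_{i=1}^ND_{\pi\circ\varphi_i}(\xi_i)^p\Big)^{1/p}\le d^{1/p}RD+(dN)^{1/p}N\eta\Lambda D=N^{1/p}\,\theta D.$$
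So some index $i$ has $D_{\pi\circ\varphi_i}(\xi_i)\le\theta D$. Together with (5), this proves Theorem 3.4. ∎

## 5. A variation: coarse embeddings

This section proves Theorem 1.3. The group will have about $L^p$ commuting copies, and its sections will be shorter by a factor of about $L$. The copies prevail in $L_p$, and the contraction prevails in $\ell_q$.

Fix $2\le p<q<\infty$ and put $n=\lceil8\cdot100^pL^{p-1}\rceil$. Then $Ln>7(100L)^p$, so Theorem 3.5 applies to $G=G(L,n)$ with exponent $p$. Since $|X|=56Ln=O(L^p)$, we can fix $L$ so large that
$$\frac{4|X|^{1/q}}{L}\le\frac14.\tag{9}$$

**5.1. The finite quotients.** Let $G'$ be the commutator subgroup of $G$. It has finite index, because $G$ is generated by finitely many involutions.

**Lemma 5.1.** *An automorphism that fixes $X$, and whose sections at all letters lie in $G'$, belongs to $G'$.*

*Proof.* Let $h@x$ denote the automorphism that fixes $X$, has section $h$ at $x$, and has trivial sections at the other letters. It suffices to show that $h@x\in G'$ for all $h\in G'$ and $x\in X$.

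First take $x=(v,0)$ with $v\in B_0$. The set of $h\in G$ with $h@x\in G'$ is a subgroup. It is normal, as we see by conjugating with $\varphi_v(G)$. By (2), $[\varphi_v(s_i),t_j]=[s_i,s_j]@x$, so this subgroup contains all commutators of generators. Hence it contains $G'$. Conjugating by rooted elements gives the statement for every $x$. ∎

Let $U_m$ be the ball of radius $m$ in $G$. By Proposition 3.2 it is closed under taking sections. Choose $r$ such that distinct elements of $U_4$ act differently on $X^r$. Let $H$ consist of the elements of $G'$ that fix $X^{r+1}$. This is a normal subgroup of finite index.

Let $H_k$ be the set of automorphisms that fix $X^k$ and whose sections at all words of length $k$ lie in $H$. Lemma 5.1 gives $H_1\subseteq H_0=H$. Applying this to the sections at level $k$ gives $H_{k+1}\subseteq H_k$. In particular, every $H_k$ is contained in $G$.

The group $G$ acts on the finite set $\Omega_k=X^k\times G/H$ by
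$$g(w,hH)=(g(w),\,g|_w\,hH).$$
The kernel of this action is $H_k$, so $H_k$ is normal and of finite index. Let $\Gamma_k$ be the Cayley graph of $G/H_k$, in which $a$ is joined to $as_j$ for $0\le j\le6$. These are the graphs of Theorem 1.3.

**5.2. The obstruction in $L_p$.**

**Proposition 5.2.** *The graphs $\Gamma_k$ do not embed coarsely into any $L_p$ space.*

*Proof.* Suppose that $f_k$ and $\rho$ are as in Section 2.3. Given $m$, choose $i\ge1$ such that no nontrivial element of $U_m$ fixes $X^i$, and let $k=i+1$.

Regard $\xi=f_k$ as a vector in $L_p(G/H_k;L_p)$, using the uniform probability measure on $G/H_k$. This is again an $L_p$ space, and $G$ acts on it by $(\pi(g)f)(a)=f(ag)$. Since $f_k$ is 1-Lipschitz, $D_\pi(\xi)\le7^{1/p}$. Theorem 3.5 gives an element $g=\psi_i(s_5)$ with $\|\pi(g)\xi-\xi\|\le7^{1/p}C$.

By (3), every element of $gH_k$ fixes $X^i$ but not $X^{i+1}$. So every such element has length greater than $m$. Thus $\operatorname{dist}(a,ag)>m$ for every vertex $a$ of $\Gamma_k$, and $\|\pi(g)\xi-\xi\|\ge\rho(m)$.

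We conclude that $\rho(m)\le7^{1/p}C$ for all $m$. This is a contradiction, since $\rho$ is unbounded. ∎

**5.3. The embedding into $\ell_q$.** We construct vectors $\zeta_k\in\ell_q(\Omega_k)$ that the generators move less and less. Identify $\Omega_{k+1}$ with $X\times\Omega_k$. The action on functions then reads
$$(gf)(g(x),\cdot)=g|_x\,f(x,\cdot).\tag{10}$$

Using the height from the proof of Proposition 3.2, define cutoff functions on $X$ by
$$\chi_j(x)=\max\Big\{0,\ 1-\frac{\operatorname{dist}(\operatorname{height}(x),I_j)}{L}\Big\}.$$
The function $\chi_j$ equals 1 over $B_j$ and vanishes over the other blocks. At most two of these functions are nonzero at any letter. Applying a generator to $x$ changes $\chi_j(x)$ by at most $1/L$.

Let $\zeta_0$ be the indicator of the trivial coset, and put
$$\zeta_{k+1}(x,\cdot)=\zeta_k+\frac12\sum_{j=0}^6\chi_j(x)\,(s_j\zeta_k-\zeta_k).$$
The right side is a convex combination of $\zeta_k$ and the vectors $s_j\zeta_k$. By induction, $\zeta_k(w,\cdot)$ is a probability distribution on $G/H$ for every $w\in X^k$.

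**Claim 5.3.** *$\|s\zeta_k-\zeta_k\|_q\le2\cdot4^{-k}$ for every generator $s$.*

*Proof of claim.* Let $\varepsilon_k$ be the maximum of the left side over the generators. Then $\varepsilon_0\le2$.

For $x\in B_j\times\{0\}$ we have $\zeta_{k+1}(x,\cdot)=(\zeta_k+s_j\zeta_k)/2$, which is fixed by $t|_x=s_j$. At all other letters $t|_x=1$. So $t\zeta_{k+1}=\zeta_{k+1}$ by (10).

For a rooted generator $s$ and any letter $x$,
$$\|\zeta_{k+1}(x,\cdot)-\zeta_{k+1}(s(x),\cdot)\|_q\le\frac{7}{2L}\,\varepsilon_k\le\frac{4\varepsilon_k}{L}.$$
Summing $q$th powers over $x$ and using (9) gives $\varepsilon_{k+1}\le\varepsilon_k/4$. ∎

**Claim 5.4.** *If $\|g\zeta_k-\zeta_k\|_q<1/|U_2|$, then $g|_w\in U_4H$ for all $w\in X^k$.*

*Proof of claim.* We first show that, for every $u\in U_2$, the vector $u\zeta_k$ is supported on $X^k\times U_2H/H$. This is clear for $k=0$. By (10), $(u\zeta_{k+1})(u(x),\cdot)$ is a combination of $u|_x\zeta_k$ and the vectors $u|_xs_j\zeta_k$. Proposition 3.2 gives $\operatorname{len}(u|_x)\le1$. So $u|_x$ and $u|_xs_j$ lie in $U_2$, and the induction goes through.

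In particular, each distribution $\zeta_k(w,\cdot)$ is supported on $U_2H/H$. It therefore gives mass at least $1/|U_2|$ to some coset $uH$ with $u\in U_2$. Then $g\zeta_k$ is at least $1/|U_2|$ at the point $(g(w),g|_wuH)$. By hypothesis, $\zeta_k$ cannot vanish at that point. Hence $g|_wu\in U_2H$, and so $g|_w\in U_4H$. ∎

**Proposition 5.5.** *The graphs $\Gamma_k$ embed coarsely into $\ell_q$.*

*Proof.* Define
$$F_k(gH_k)=\big(2^i\,g\zeta_i\big)_{0\le i\le k}\in\ell_q(\Omega_0\sqcup\dots\sqcup\Omega_k).$$
This is well defined because $H_k\subseteq H_i$ for $i\le k$. By Claim 5.3, the images of adjacent vertices are at distance at most $\sum_i2^i\cdot2\cdot4^{-i}\le4$. So $F_k/4$ is 1-Lipschitz.

Both the graph metric and $\|F_k(a)-F_k(b)\|_q$ are invariant under left multiplication. It therefore suffices to prove the following: if $\|F_k(gH_k)-F_k(H_k)\|_q\le m$, then $gH_k$ contains an element whose length is bounded in terms of $m$, independently of $k$.

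Choose $j$ with $2^j>m|U_2|$. The finitely many graphs with $k<j$ have bounded diameter, so assume $k\ge j$. For $j\le i\le k$ we have
$$\|g\zeta_i-\zeta_i\|_q\le2^{-i}m<1/|U_2|.$$
By Claim 5.4, for each word $w$ of length between $j$ and $k$ there is $u_w\in U_4$ with $g|_w\in u_wH$.

These elements are consistent with one another. Let $w$ have length at least $j$ and less than $k$, and let $x\in X$. The automorphisms $g|_w$ and $u_w$ agree on $X^{r+1}$, so $g|_{wx}$ and $u_w|_x$ agree on $X^r$. Also $g|_{wx}$ and $u_{wx}$ agree on $X^r$. Both $u_w|_x$ and $u_{wx}$ lie in $U_4$, so the choice of $r$ gives
$$u_w|_x=u_{wx}.\tag{11}$$

Let $\tilde g$ be the automorphism that agrees with $g$ on $X^j$ and has section $u_w$ at each $w\in X^j$. Recall that $g|_w$ and $u_w$ agree on $X$. Using this and (11), induction on $i=j,\dots,k$ shows that $\tilde g$ agrees with $g$ on $X^i$ and has section $u_w$ at each $w\in X^i$.

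For $i=k$, this says that $g^{-1}\tilde g$ fixes $X^k$ and has sections $(g|_w)^{-1}u_w\in H$ there. Hence $\tilde g\in gH_k$, and in particular $\tilde g\in G$.

Finally, $\tilde g$ is determined by a permutation of $X^j$ and a list of $|X|^j$ elements of $U_4$. It therefore lies in a finite subset of $G$ that depends only on $j$. Its length is thus bounded in terms of $m$. ∎

Propositions 5.2 and 5.5 together prove Theorem 1.3.

Two related questions are not settled here. The first is amenability at the exponent 2 itself, which is the case of post-critically finite rational maps whose Julia set is the whole sphere. The second is whether the sequence of finite groups in Theorem 1.3 can be replaced by one finitely generated group.
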